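# Global regularity for a three-dimensional irrotational ideal fluid beneath an undamped elastic plate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a three-dimensional, horizontally periodic, irrotational ideal fluid of infinite depth whose free surface is a linear elastic plate. There is no viscosity and no damping. We prove that smooth initial data of arbitrary size generate a unique global smooth solution. We also construct global weak solutions for all data of finite energy and prove weak–strong uniqueness. Previous global results for this system concerned two-dimensional fluids.

## 1. Introduction

### 1.1. The problem

Let $g\ge0$, $\nabla=\nabla_x$ and $\Omega_\eta=\{(x,y)\in\mathbb T^2\times\mathbb R: y<\eta(x)\}$. We study

$$
\begin{aligned}
&\Delta_{x,y}\phi=0,\qquad \phi_t+\tfrac12|\nabla_{x,y}\phi|^2+P+gy=0&&\text{in }\Omega_{\eta(t)},\\
&\eta_t=\phi_y-\nabla\eta\cdot\nabla\phi,\qquad \eta_{tt}+\Delta^2\eta=P&&\text{on }y=\eta .
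\end{aligned}\tag{1.1}
$$

The mean of $\eta$ is conserved. Throughout, $\eta$ and $\theta=\eta_t$ have mean zero. We write $\|\cdot\|_q$ for the norm of $L^q(\mathbb T^2)$ and $\langle\cdot,\cdot\rangle$ for the $L^2(\mathbb T^2)$ pairing.

A surface $\eta\in H^2(\mathbb T^2)$ is continuous but need not be Lipschitz, so we formulate the problem for continuous $\eta$. Let $\dot H^1(\Omega_\eta)$ consist of the $\varphi\in H^1_{\rm loc}(\Omega_\eta)$ with $\nabla_{x,y}\varphi\in L^2$. Integration along vertical lines defines the trace on any continuous graph $\zeta\le\eta$, and

$$
\|\varphi(\cdot,\zeta_1)-\varphi(\cdot,\zeta_2)\|_2^2\le\|\zeta_1-\zeta_2\|_\infty\int_{\text{between the graphs}}|\varphi_y|^2.\tag{1.2}
$$

Comparison with a flat level bounds the $L^2$ norm of $\varphi(\cdot,\eta)$, modulo constants, by $C(\|\eta\|_\infty)\|\nabla_{x,y}\varphi\|_{L^2}$. Hence each mean-zero $f\in L^2$ has a *potential* $\phi\in \dot H^1(\Omega_\eta)$, defined by

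$$
\int_{\Omega_\eta}\nabla_{x,y}\phi\cdot\nabla_{x,y}\varphi=\langle f,\varphi(\cdot,\eta)\rangle\qquad\text{for all }\varphi\in\dot H^1(\Omega_\eta).\tag{1.3}
$$

We normalize it so that $K(\eta)f:=\phi(\cdot,\eta)$ has mean zero. The operator $K=K(\eta)$ is symmetric and nonnegative, and it inverts the Dirichlet-to-Neumann operator $G(\eta)$.

With $\mathcal L=\Delta^2+g$ and $\phi$ the potential of $\theta$, the formulation of (1.1) in [AKT] reads

$$
\partial_t(\theta+\psi)+N+\mathcal L\eta=0,\qquad \psi=K(\eta)\theta,\qquad N=\operatorname{div}\int_{-\infty}^\eta\phi_y\nabla\phi\,dy.\tag{1.4}
$$

The energy is $\mathcal E=\frac12\big(\|\theta\|_2^2+\langle\theta,K\theta\rangle+\langle\mathcal L\eta,\eta\rangle\big)$.

A *weak solution* is a function $\eta\in L^\infty(\mathbb R;H^2)\cap W^{1,\infty}(\mathbb R;L^2)$ such that $\theta$ is weakly continuous in $L^2$, (1.4) holds in distributions, and $\mathcal E(t)\le\mathcal E(0)$ for all $t$.

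### 1.2. Previous results

- Alazard, Kukavica and Tuffaha [AKT] constructed global finite-energy weak solutions for a **two-dimensional** fluid, with $x\in\mathbb T$. They remark that their method would reach $x\in\mathbb T^2$ if $\Delta^2$ were replaced by $\Delta^{2+\varepsilon}$.
- Alazard, Shao and Yang [ASY] proved global well-posedness for $(\eta,\theta+\psi)\in H^2(\mathbb R)\times L^2(\mathbb R)$, with propagation of regularity. The fluid is again **two-dimensional**. Wang and Yang [WY] treat a damped version.
- For a **three-dimensional** fluid, Kukavica and Tuffaha [KT] and Aydın, Kukavica and Tuffaha [AyKT] proved **local** existence and uniqueness, down to $(\eta,\theta)\in H^{4+\delta}\times H^{2+\delta}$. They work in finite depth and allow vorticity.

To my knowledge, no global existence theorem for general large data, weak or strong, was known in three dimensions.

### 1.3. New results

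**Theorem 1.** *For every mean-zero $(\eta_0,\theta_0)\in H^2(\mathbb T^2)\times L^2(\mathbb T^2)$ there is a global weak solution with these data.*

Data independent of $x_2$ recover the main theorem of [AKT]. Our main result is the following.

**Theorem 2.** *Let $s\ge2$, and let $(\eta_0,\theta_0)\in H^{s+2}(\mathbb T^2)\times H^s(\mathbb T^2)$ have mean zero and arbitrary size.*

1. *There is a unique solution $(\eta,\theta)\in C(\mathbb R;H^{s+2}\times H^s)$ of (1.4) with these data. It conserves energy. For $C^\infty$ data it gives a global $C^\infty$ solution of (1.1).*
2. *Every weak solution with the same data coincides with it.*
3. *Let $Y^2=\|\Delta^2\eta\|_2^2+\|\Delta\theta\|_2^2$. For every $\varepsilon>0$,*
$$
\log(2+Y(t))\le C(\varepsilon,g,\mathcal E(0))\big(\log(2+Y(0))+|t|^{2+\varepsilon}\big).\tag{1.5}
$$

We do not claim uniqueness for data that are only in $H^2\times L^2$.

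### 1.4. Method

As in [ASY], we view the plate equation as a Schrödinger equation. When $Y\sim\Lambda^2$, the fluid is a perturbation on time windows of length $1/\Lambda$. We construct a modified energy of size $\Lambda^4$ and show that it changes by only $L^C\Lambda^3\sqrt{\log\Lambda}$ per window, where $L$ bounds the slope. We then show that $L\lesssim\log\log\Lambda$ on nearly all windows. The times needed to double $\Lambda$ therefore have a divergent sum.

Several tools are adapted from other problems. Modified energies built from time derivatives appear in [PTV], and short-time Fourier restriction norms in [IKT]. Lemma 5.1 is a nonlinear Loomis–Whitney inequality in the tradition of [BCW, BHHT, KSt]. Such inequalities were combined with short-time analysis on the torus in [KS]. We also use the Prager–Synge duality argument and the relative energy method of Dafermos and DiPerna.

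**Conventions.** We write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The parameters $\lambda,\mu,\nu,\omega,M,\Lambda$ are dyadic. The smooth radial Littlewood–Paley truncation $f_{\le\lambda}$ has symbol $1$ for $|\xi|\le\lambda$ and $0$ for $|\xi|\ge2\lambda$, and $f_\lambda=f_{\le\lambda}-f_{\le\lambda/2}$.

Put $p=\nabla\eta$, and let $L\ge1+\|p\|_\infty$. Constants in $\lesssim$ may depend on $g$ and on a bound for the energy. The notation $X\lessapprox X'$ means $X\lesssim L^CX'$ with an absolute exponent $C$.

## 2. The Neumann problem

### 2.1. Continuous surfaces

**Lemma 2.1.** *If $\phi$ is the potential of $f$, then for all $r>0$*
$$
\int_{\eta-r<y<\eta}|\nabla_{x,y}\phi|^2\le4r\|f\|_2^2 .
$$

*Proof.* Call the left side $Q$, and let $\phi^r(x,y)=\phi(x,y-r)$. By (1.3) and (1.2),
$$
Q=\int_{\Omega_\eta}\big(|\nabla_{x,y}\phi|^2-|\nabla_{x,y}\phi^r|^2\big)\le2\int_{\Omega_\eta}\nabla_{x,y}\phi\cdot\nabla_{x,y}(\phi-\phi^r)\le2\|f\|_2(rQ)^{1/2}.\qquad\square
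$$

**Lemma 2.2.** *Suppose $\eta_n\to\eta$ uniformly and $f_n\rightharpoonup f$ in $L^2$. Then $K(\eta_n)f_n\to K(\eta)f$ in $L^2$, and the gradients of the potentials, extended by zero, converge in $L^2(\mathbb T^2\times\mathbb R)$.*

*Proof.* The gradients are bounded in $L^2$. Renormalize the harmonic functions $\phi_n$ to have mean zero on a fixed flat level below all the graphs. A subsequence converges in $C^1_{\rm loc}(\Omega_\eta)$ to some $\phi\in\dot H^1(\Omega_\eta)$.

Below that level, Fourier series show that the gradients decay exponentially, uniformly in $n$. So they converge in $L^2(\{y<\eta-r\})$ for each $r>0$. By Lemma 2.1, the rest of $\Omega_{\eta_n}$ carries energy $O(r)$ for large $n$. The gradients therefore converge strongly, and (1.2) gives convergence of the traces.

To identify $\phi$, take $\varphi\in\dot H^1(\Omega_\eta)$ and test the equation for $\phi_n$ with $\varphi(x,y-r)$. Letting $n\to\infty$ and then $r\to0$, using (1.2), gives (1.3). The limit is unique, so the whole sequence converges. $\square$

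### 2.2. Smooth surfaces

Now let $\eta$ and $f$ be smooth. Put $z=y-\eta(x)$, $\mathbb H=\mathbb T^2\times(-\infty,0)$ and $D=(\nabla,\partial_z)$. Write $\|\cdot\|_{\mathbb H}$ for the $L^2(\mathbb H)$ norm.

Let $\Phi$ and $v=(V,B)$ be the pullbacks to $\mathbb H$ of $\phi$ and $(\nabla\phi,\phi_y)$. An underline denotes the value at $z=0$. Set $Wf=D\Phi=(V+pB,B)$. Then (1.3) becomes

$$
\int_{\mathbb H}A\,Wf\cdot D\varphi=\langle f,\underline\varphi\rangle,\qquad A=A(p)=\begin{pmatrix}I&-p\\-p^T&1+|p|^2\end{pmatrix}.\tag{2.1}
$$

The eigenvalues of $A$ lie between $cL^{-2}$ and $CL^2$. For $\mathcal G\in L^2(\mathbb H)^3$, let $\mathcal P\mathcal G$ be the square-integrable gradient satisfying $\int A\,\mathcal P\mathcal G\cdot D\varphi=\int\mathcal G\cdot D\varphi$ for all $\varphi$. Then $\|\mathcal P\|\lessapprox1$. On the boundary,

$$
\underline B=\frac{f+p\cdot\nabla Kf}{1+|p|^2},\qquad \underline V=\nabla Kf-p\underline B.\tag{2.2}
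$$

Lemma 2.1 gives

$$
\|e^{\lambda z}Wf\|_{\mathbb H}\lessapprox\lambda^{-1/2}\|f\|_2,\qquad \|\underline v\|_2\le2\|f\|_2.\tag{2.3}
$$

For the first bound, integrate the lemma against $2\lambda e^{-2\lambda r}dr$. For the second, divide by $r$ and let $r\to0$. Slope-independent Rellich inequalities of this second kind are due to Agrawal and Alazard [AA]. By (2.2) and duality,

$$
\|\nabla Kf\|_2\le2L\|f\|_2,\qquad\|K\operatorname{div}\mathbf f\|_2\le2L\|\mathbf f\|_2.\tag{2.4}
$$

Let $N(f)=\operatorname{div}\int_{-\infty}^\eta\phi_y\nabla\phi\,dy$. Differentiating and using harmonicity, as in [AKT], gives

$$
N(f)=\tfrac12|\underline v|^2-\underline Bf,\qquad\text{hence}\qquad\|N(f)\|_1\le4\|f\|_2^2.\tag{2.5}
$$

**Shape derivatives.** Put $k(f,f')=\langle f,K(\eta)f'\rangle$, and denote its derivatives with respect to $\eta$ by $k',k'',k'''$. Differentiating (2.1) gives

$$
k'[\zeta](f,f)=-\int_{\mathbb H}A'(p)[\nabla\zeta]\,Wf\cdot Wf=2\int_{\mathbb H}BV\cdot\nabla\zeta=-2\langle\zeta,N(f)\rangle.\tag{2.6}
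$$

By polarization,

$$
|k'[\zeta](f,f')|\le8\|\zeta\|_\infty\|f\|_2\|f'\|_2.\tag{2.7}
$$

Let $\tilde\zeta$ be a smooth extension of $\zeta$ to $\mathbb H$ with bounded gradient. Then for $j=2,3$,

$$
|k^{(j)}[\zeta,\dots,\zeta](f,f')|\lessapprox\|D\tilde\zeta\|_{L^\infty}^{j-2}\,\big\||D\tilde\zeta|Wf\big\|_{\mathbb H}\big\||D\tilde\zeta|Wf'\big\|_{\mathbb H}.\tag{2.8}
$$

To see this, parametrize $\Omega_{\eta+\epsilon\zeta}$ by $y=z+\eta+\epsilon\tilde\zeta$. The matrix in (2.1) becomes
$$
\begin{pmatrix}bI&-q\\-q^T&(1+|q|^2)/b\end{pmatrix},\qquad q=p+\epsilon\nabla\tilde\zeta,\quad b=1+\epsilon\partial_z\tilde\zeta .
$$
Its $i$-th derivative $A_i$ at $\epsilon=0$ satisfies $|A_i|\lessapprox|D\tilde\zeta|^i$. By the rule for differentiating an inverse operator, $k^{(j)}$ is a linear combination of the terms $\int Wf\cdot A_{i_1}\mathcal PA_{i_2}\cdots\mathcal PA_{i_r}Wf'$ with all $i_l\ge1$ and $\sum i_l=j$. Each of them obeys (2.8).

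The next lemma approximates $W$ by freezing the slope.

**Lemma 2.3.** *There are smooth functions $w_m(q,z)$, $m\in\mathbb Z^2$, with*
$$
|\partial_q^\alpha w_m(q,z)|\lesssim\langle q\rangle^C\langle m\rangle^{-3}\langle z\rangle^{-2}\qquad(|\alpha|\le2),\tag{2.9}
$$
*and with the following property. If $f$ has spectrum in $\lambda/2\le|\xi|\le2\lambda$, then*
$$
W^0_\lambda f:=\sum_mw_m(p(x),\lambda z)f(x+m/\lambda)
$$
*satisfies*
$$
\|W_\lambda^0f\|_{L^2_zL^4_x}\lessapprox\lambda^{-1/2}\|f\|_4,\qquad\|Wf-W^0_\lambda f\|_{\mathbb H}\lessapprox\lambda^{-3/2}\|\nabla p\|_4\|f\|_4 .
$$

*Proof.* Define
$$
r=\sqrt{(1+|q|^2)|\xi|^2-(q\cdot\xi)^2}\ge|\xi|,\qquad\kappa=\frac{r+iq\cdot\xi}{1+|q|^2},\qquad \mathsf e=\frac{e^{z\kappa}}r,\qquad w=(i\xi,\kappa)\mathsf e .
$$
The symbol $\sigma=(\sigma_h,\sigma_3)=A(q)w$ satisfies $\sigma_3=e^{z\kappa}$ and $i\xi\cdot\sigma_h+\partial_z\sigma_3=0$. Put
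$$
\mathsf m=-i\xi\sigma_3/|\xi|^2,\qquad \mathsf n=-i\xi^\perp\cdot\sigma_h/|\xi|^2,
$$
so that $\sigma=(-\partial_z\mathsf m+i\xi^\perp\mathsf n,\ i\xi\cdot\mathsf m)$.

Write $\operatorname{Op}(\mathsf s)f=\sum_\xi\mathsf s(p(x),\xi,z)\hat f(\xi)e^{ix\cdot\xi}$. Our symbols satisfy $\mathsf s(q,\xi,z)=\lambda^{-j}\mathsf s(q,\xi/\lambda,\lambda z)$. Here $j=0$ for $w$, and $j=1$ for $\mathsf e,\mathsf m,\mathsf n$ and their $q$-derivatives. On $1/4\le|\xi|\le3$, each derivative of $\mathsf s$ is bounded by a polynomial in $|q|$ and $|z|$ times $e^{z/(4\langle q\rangle^2)}$.

Multiply $\mathsf s$ by a radial cutoff supported in this annulus and equal to $1$ on $1/2\le|\xi|\le2$. Expanding in a Fourier series in $\xi\in(-\pi,\pi)^2$ gives
$$
\operatorname{Op}(\mathsf s)f=\lambda^{-j}\sum_m\mathsf s_m(p(x),\lambda z)f(x+m/\lambda),
$$
with coefficients obeying (2.9). Therefore
$$
\|\operatorname{Op}(\mathsf s)f\|_{L^2_zL^4_x}\lessapprox\lambda^{-j-1/2}\|f\|_4.\tag{2.10}
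$$

Take $W^0_\lambda=\operatorname{Op}(w)$, which proves the first estimate. For the second, let $\Phi^0=\operatorname{Op}(\mathsf e)f$ and
$$
\Sigma=\big(-\partial_z\operatorname{Op}(\mathsf m)f+\nabla^\perp\operatorname{Op}(\mathsf n)f,\ \operatorname{div}\operatorname{Op}(\mathsf m)f\big).
$$
The field $\Sigma$ is exactly divergence free and decays exponentially. Also $\underline\Sigma_3=f$, because $\mathsf m|_{z=0}=-i\xi/|\xi|^2$. Thus
$$
\int A(Wf-D\Phi^0)\cdot D\varphi=\int(\Sigma-AD\Phi^0)\cdot D\varphi ,
$$
that is, $Wf-D\Phi^0=\mathcal P(\Sigma-AD\Phi^0)$.

The components of $D\Phi^0-W^0_\lambda f$ and $\Sigma-AW^0_\lambda f$ are sums of terms $\partial_ip_l\operatorname{Op}(\partial_{q_l}\mathsf s)f$ with $\mathsf s\in\{\mathsf e,\mathsf m,\mathsf n\}$. Hölder's inequality and (2.10) finish the proof. $\square$

## 3. Approximate solutions and proof of Theorem 1

Let $\Pi=\Pi_n$ project onto the modes $0<|\xi|\le n$. On the real functions in its range, consider the Lagrangian $\frac12\big(\|\theta\|_2^2+k(\theta,\theta)-\langle\mathcal L\eta,\eta\rangle\big)$. By (2.6), its Euler–Lagrange equation is

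$$
\partial_t(\theta+\Pi\psi)+\Pi N+\mathcal L\eta=0,\qquad(\eta,\theta)(0)=\Pi(\eta_0,\theta_0),\tag{3.1}
$$

where $\psi=K(\eta)\theta$ and $N=N(\theta)$. Since $I+\Pi K\ge I$ on the range of $\Pi$, this is a smooth ODE. It conserves $\mathcal E$, so its solution $\eta_n$ is global. The initial energies converge by Lemma 2.2.

The functions $\eta_n$ are bounded in $L^\infty H^2\cap W^{1,\infty}L^2$. The functions $u_n=\theta_n+\Pi_n\psi_n$ are bounded in $L^\infty L^2$, and by (2.5) also in $W^{1,\infty}H^{-2}$. Along a subsequence, $\eta_n\to\eta$ locally uniformly in $(t,x)$, and $u_n(t)\rightharpoonup u(t)$ for every $t$, with $u$ weakly continuous.

By Lemma 2.2, any weak limit point $\theta(t)$ of $\theta_n(t)$ solves $(I+K(\eta(t)))\theta(t)=u(t)$. This operator is injective, so $\theta_n(t)\rightharpoonup\theta(t)$ for every $t$. The same argument shows that $\theta$ is weakly continuous, and clearly $\theta=\eta_t$.

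Lemma 2.2 also gives strong $L^2$ convergence of the velocities at every time. Dominated convergence lets us pass to the limit in $N$, and hence in (3.1). The energy inequality follows by lower semicontinuity. This proves Theorem 1. $\square$

If the data are independent of $x_2$, so are the approximations. Then $p$ is bounded, and (2.4) and Lemma 2.2 give $\psi\in L^\infty H^1\cap C(\mathbb R;L^2)$. This recovers the theorem of [AKT].

**In Sections 4–7, $\eta$ is a solution of (3.1), and all constants are independent of $n$.**

## 4. A modified energy

Set
$$
a=\theta_t,\qquad U=\theta+i\Delta\eta,\qquad S_\pm=\partial_t\mp i\Delta,\qquad F=a+\Delta^2\eta .
$$
Then $S_+U=S_-\bar U=F$, $\|U\|_2\lesssim1$ and $Y=\|\Delta U\|_2$.

Lannes's shape derivative formula [La], recalled in [AKT], is
$$
\partial_t(G\psi)=G(\psi_t-\underline B\theta)-\operatorname{div}(\underline V\theta).
$$
Together with (2.5), it turns (3.1) into

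$$
(I+\Pi K)a+\mathcal L\eta=-\Pi\mathcal N,\qquad\mathcal N=K\operatorname{div}(\underline V\theta)+\tfrac12|\underline v|^2.\tag{4.1}
$$

We work at times when, for some $\Lambda\ge4$,

$$
Y\le4\Lambda^2,\qquad1+\|p\|_\infty\le L.\tag{H}
$$

Put $\ell=\log\Lambda$. Interpolation gives $\|U\|_{H^r}\lesssim\Lambda^r$ for $0\le r\le2$. For $f=\theta$ or $f=\nabla p$ it gives

$$
\|f\|_\infty\lesssim\Lambda,\qquad\|f\|_4\lesssim\Lambda^{1/2},\qquad\|\nabla f\|_4\lesssim\Lambda^{3/2}.\tag{4.2}
$$

Bernstein's inequality and Cauchy–Schwarz give the Brezis–Gallouët bound

$$
\|p_\lambda\|_\infty\lesssim\|U_\lambda\|_2\lesssim\langle\lambda/\Lambda\rangle^{-2},\qquad\|p\|_\infty\lesssim\ell^{1/2}.\tag{4.3}
$$

**Lemma 4.1.** *Under (H), $\|F\|_2+\|\Pi Ka\|_2\lessapprox\Lambda$ and $\|a\|_2+\|\nabla F\|_2\lessapprox\Lambda^2$.*

*Proof.* Let $\|f\|_*=\|e^{\Lambda z}f\|_{\mathbb H}$, and let $\Phi$ be the flattened potential of $\theta$. By (2.3), $\|D\Phi\|_*\lessapprox\Lambda^{-1/2}$.

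Apply a horizontal derivative $\partial^\alpha$ of order $j\in\{1,2\}$ to (2.1) and test with $e^{2\Lambda z}\partial^\alpha\Phi$. Ellipticity and the trace bound $\|\partial^\alpha\psi\|_{H^{1/2}}\lesssim\|D(e^{\Lambda z}\partial^\alpha\Phi)\|_{\mathbb H}$ give
$$
\|\partial^\alpha\psi\|_{H^{1/2}}+\|D\partial^\alpha\Phi\|_*\lessapprox\Lambda\|\partial^\alpha\Phi\|_*+\|\theta\|_{H^{j-1/2}}+\|[\partial^\alpha,A]D\Phi\|_* .
$$

For $j=1$ the right side is $\lessapprox\Lambda^{1/2}$, since $\|\nabla A\|_\infty\lessapprox\Lambda$. The inequality $\|f\|_4^2\lesssim\|f\|_2\|f\|_{H^1}$ then gives $\|e^{\Lambda z}D\Phi\|_{L^2_zL^4_x}\lessapprox1$. Since $\|\nabla^2A\|_4\lessapprox\Lambda^{3/2}$, the right side for $j=2$ is $\lessapprox\Lambda^{3/2}$.

By $H^{1/2}\subset L^4$, (2.2) and (4.2), we get $\|\underline v\|_4\lessapprox\Lambda^{1/2}$ and $\|\nabla\underline v\|_4\lessapprox\Lambda^{3/2}$. Then (2.4) yields $\|\mathcal N\|_2\lessapprox\Lambda$ and $\|\nabla\mathcal N\|_2\lessapprox\Lambda^2$.

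Equation (4.1) can be written in the two forms
$$
(I+\Pi K)F=\Pi K\Delta^2\eta-g\eta-\Pi\mathcal N,\qquad F=-\Pi Ka-g\eta-\Pi\mathcal N .
$$
The first, with $K\ge0$ and $\|K\Delta^2\eta\|_2\le2L\|\nabla\Delta\eta\|_2$, bounds $\|F\|_2$ and hence $\|a\|_2$. The second then bounds $\|\Pi Ka\|_2$ and, by (2.4), $\|\nabla F\|_2$. $\square$

Write $k_j=k^{(j)}[\theta,\dots,\theta]$ and define
$$
E=\|a\|_2^2+k(a,a)+\langle\mathcal L\theta,\theta\rangle-\tfrac12k_2(\theta,\theta).
$$
In (2.8) we use the extension $\tilde\theta=\sum_\lambda e^{\lambda z}\theta_\lambda$. By (2.3) and Bernstein's inequality,

$$
Z(f):=\big\||D\tilde\theta|Wf\big\|_{\mathbb H}\lessapprox\|f\|_2\sum_\lambda\lambda^{1/2}\|\theta_\lambda\|_\infty\lesssim\Lambda^{3/2}\|f\|_2.\tag{4.4}
$$

**Lemma 4.2.** *We have*
$$
\dot E=-3k_1(a,a)-3k_2(\theta,a)-\tfrac12k_3(\theta,\theta).\tag{4.5}
$$
*Under (H), $|E-Y^2|\lessapprox\Lambda^3$.*

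*Proof.* Pair (3.1) with a fixed $\zeta=\Pi\zeta$, use (2.6), and differentiate in time:
$$
\begin{aligned}
&\langle\dot a,\zeta\rangle+k(\dot a,\zeta)+2k_1(a,\zeta)+k'[a](\theta,\zeta)+k_2(\theta,\zeta)\\
&\qquad-k'[\zeta](\theta,a)-\tfrac12k''[\zeta,\theta](\theta,\theta)+\langle\mathcal L\theta,\zeta\rangle=0 .
\end{aligned}
$$
Now take $\zeta=a$. The two terms containing $k'[a]$ cancel, leaving
$$
\frac d{dt}\big(\|a\|_2^2+k(a,a)+\langle\mathcal L\theta,\theta\rangle\big)=-3k_1(a,a)-2k_2(\theta,a)+k''[a,\theta](\theta,\theta).
$$
On the other hand,
$$
\frac d{dt}k_2(\theta,\theta)=k_3(\theta,\theta)+2k''[a,\theta](\theta,\theta)+2k_2(\theta,a).
$$
These identities give (4.5). The last claim follows from $a=F-\Delta^2\eta$, Lemma 4.1, and $|k_2(\theta,\theta)|\lessapprox Z(\theta)^2\lessapprox\Lambda^3$. $\square$

## 5. Short-time dispersive estimates

### 5.1. Linear and bilinear estimates

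We use two published results, specialized to $\mathbb T^2$.

- [BGT, Lemma 2.5]: for $\varphi\in C_c^\infty(\mathbb R)$ there is $c>0$ such that $\|e^{it\Delta}\varphi(\lambda^{-2}\Delta)\|_{L^1\to L^\infty}\lesssim|t|^{-1}$ for $|t|\le c/\lambda$.
- [H, Theorem 1.2]: if $f$ and $f'$ have frequencies of size $\nu\le\lambda$ respectively, then $\|e^{it\Delta}f\,e^{it\Delta}f'\|_{L^2([0,1/\lambda]\times\mathbb T^2)}\lesssim(\nu/\lambda)^{1/2}\|f\|_2\|f'\|_2$.

Let $J$ be an interval of length at most $1/\omega$, with left endpoint $t_J$. For a function $u$ with an assigned sign, put
$$
[u]=\|u(t_J)\|_2+\omega^{-1/2}\|S_\pm u\|_{L^2(J\times\mathbb T^2)}.
$$
If $u$ has spectrum in $|\xi|\le8\lambda$ with $\lambda\le\omega$, then on $J$

$$
\|u\|_{L^\infty L^2}+\|u\|_{L^4L^4}+\lambda^{-1/3}\|u\|_{L^3L^\infty}+(\log2\lambda)^{-1/2}\|u\|_{L^2L^\infty}\lesssim[u].\tag{5.1}
$$

If $u$ and $u'$ have frequencies of size $\nu\le\lambda\le\omega$, then

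$$
\|uu'\|_{L^2(J\times\mathbb T^2)}\lesssim(\nu/\lambda)^{1/2}[u][u'].\tag{5.2}
$$

For free solutions, (5.1) is the usual $TT^*$ consequence of the kernel bound $\min(\lambda^2,|t|^{-1})$. The two $L^\infty_x$ estimates use Young's inequality in time. Duhamel's formula gives (5.1) and (5.2) in general. Conjugating a factor does not change the left sides, so the signs do not matter.

### 5.2. A trilinear estimate

On $\mathbb R\times\mathbb T^2$, the *modulation* of a function with sign $\epsilon$ is $\tau+\epsilon|\xi|^2$. Let $Q_\omega$ restrict its absolute value to $[0,\omega]$. For $M>\omega$, let $Q_M$ restrict it to $(M/2,M]$. Define
$$
\|u\|_X=\sum_{M\ge\omega}M^{1/2}\|Q_Mu\|_{L^2}.
$$
We record two properties.

**(a)** A function on $J$ has an extension with the same spatial spectrum and $\|u\|_X\lesssim[u]$. Indeed, continue it by the free flow and cut off in time at scale $1/\omega$. Then $\omega^{1/2}\|u\|_{L^2}+\omega^{-1/2}\|S_\pm u\|_{L^2}\lesssim[u]$, and this quantity controls $\|u\|_X$.

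**(b)** If $u$ has spectrum in $|\xi|\le8\omega$, then $\|Q_Mu\|_{L^4}\lesssim M^{1/2}\|Q_Mu\|_{L^2}$. Indeed, apply (5.1), with $M$ in place of $\omega$, on consecutive intervals of length $1/M$. On each of them, $[Q_Mu]^2\lesssim M\|Q_Mu\|_{L^2}^2+M^{-1}\|S_\pm Q_Mu\|_{L^2}^2$. Then sum over the intervals.

**Lemma 5.1.** *Let $u_1,u_2,u_3$ have arbitrary signs and spectra in $\lambda_j/8\le|\xi|\le8\lambda_j$, where $1\le\lambda_j\le\omega$. With $\mu=\min\lambda_j$ and $\lambda=\max\lambda_j$,*
$$
\Big|\iint u_1u_2u_3\,dx\,dt\Big|\lesssim(\mu\lambda)^{-1/2}\prod_j\|u_j\|_X .
$$

*Proof.* We may assume $u_j=Q_{M_j}u_j$. Fix a small absolute constant $\delta>0$. If some $M_j\ge\delta\mu\lambda$, put that factor in $L^2$ and the other two in $L^4$, and use (b).

Otherwise, split $u_j$ into $O(M_j/\omega)$ pieces, each with modulation in an interval of length $\omega$. By Cauchy–Schwarz, it suffices to prove the bound $\omega^{3/2}(\mu\lambda)^{-1/2}\prod\|u_j\|_{L^2}$ for three such pieces.

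Let $f_j(\xi)=\|\hat u_j(\cdot,\xi)\|_{L^2_\tau}$. Young's inequality in $\tau$ bounds the integral by
$$
C\omega^{1/2}\sum f_1(\xi_1)f_2(\xi_2)f_3(\xi_3).
$$
The sum runs over $\xi_1+\xi_2+\xi_3=0$ with $\sum\epsilon_j|\xi_j|^2$ in a fixed subinterval of $[-3\delta\mu\lambda,3\delta\mu\lambda]$ of length $3\omega$.

If the three signs agree, the sum is empty. Otherwise, renumber so that $\epsilon_1=\epsilon_2=-\epsilon_3$ and $\lambda_1\le\lambda_2$. For a nonempty sum, $\lambda_2\sim\lambda$. The constraint implies $|\xi_1\cdot\xi_2-\sigma|\le\omega$ for a fixed $\sigma$ with $|\sigma|\le2\delta\mu\lambda$.

Apply Cauchy–Schwarz first in $\xi_1$ and then in $\xi=\xi_2$. The sum is at most
$$
\|f_2\|_{\ell^2}\Bigg(\sum_{|\xi|\sim\lambda}\ \sum_{\alpha:\,|\alpha\cdot\xi-\sigma|\le\omega}f_1(\alpha)^2\sum_{\beta:\,|(\beta-\xi)\cdot\xi-\sigma|\le\omega}f_3(-\beta)^2\Bigg)^{1/2}.
$$
It therefore suffices to show, for fixed $|\alpha|\gtrsim\mu$ and $|\beta|\lesssim\lambda$, that

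$$
\#\big\{\xi\in\mathbb Z^2:|\xi|\sim\lambda,\ |\alpha\cdot\xi-\sigma|\le\omega,\ |(\beta-\xi)\cdot\xi-\sigma|\le\omega\big\}\lesssim\frac{\omega^2}{\mu\lambda}.\tag{5.3}
$$

Since $|\alpha|\lesssim\lambda\le\omega$, the unit squares centered at these points satisfy the same conditions with $C\omega$ in place of $\omega$. We estimate the area of that region.

Use orthonormal coordinates $\xi=(s,s')$ in which $\alpha=(0,|\alpha|)$. The first inequality confines $s'$ to an interval of length $O(\omega/\mu)$ and gives $|s'|\lesssim\delta\lambda$. Thus $|s|\sim\lambda$.

For fixed $s'$, the second inequality confines $q(s)=\beta_1s-s^2$ to an interval of length $O(\omega)$ and gives $|q(s)|\lesssim\delta\lambda^2$. Hence $|q'(s)|=|q(s)/s-s|\gtrsim\lambda$. As $q$ is at most two-to-one, the admissible $s$ have measure $O(\omega/\lambda)$. This proves (5.3). $\square$

### 5.3. Coefficients depending on the slope

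Assume that (H) holds on $J$ and that $\omega\ge\Lambda$. Lemma 4.1 gives $[U_\nu]\lessapprox\langle\nu/\Lambda\rangle^{-2}$ for $\nu\le\omega$, and $\sum_\nu[U_\nu]^2\lessapprox1$. Applying Cauchy–Schwarz to the $O(\ell)$ frequencies $\nu\le\Lambda$, we obtain

$$
[U_\nu]\lessapprox\langle\nu/\Lambda\rangle^{-2}\quad(\nu\le\omega),\qquad\sum_{\nu\le\omega}[U_\nu]\lessapprox\ell^{1/2}.\tag{5.4}
$$

A *wave of frequency $\lambda$* is the image of $U_\lambda$ (sign $+$) or $\bar U_\lambda$ (sign $-$) under a spatial Fourier multiplier of size $O(1)$. It satisfies $[u]\lesssim[U_\lambda]$. The components of $\lambda^{-j}\nabla^j\theta_\lambda$ and $\lambda^{2-j}\nabla^j\eta_\lambda$, and their translates, are sums of two waves.

**Lemma 5.2.** *Let $u_j$ be waves of frequencies $\mu=\lambda_1\le\lambda_2\le\lambda_3=\lambda$, and let $\omega=\max(\lambda,\Lambda)$. Let $\chi$ be Lipschitz on $\mathbb R$ and supported in $J$, with $|\chi|\lesssim1$ and $|\chi'|\lesssim\omega$. Suppose $|\partial^\alpha b(q)|\lesssim\langle q\rangle^C$ for $|\alpha|\le2$. Then*
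$$
\Big|\iint\chi\,b(p)\,u_1u_2u_3\Big|\lessapprox\ell^{1/2}(\mu\lambda)^{-1/2}\prod_j[u_j].
$$

*Proof.* Let $I$ be any interval of length at most $1/\Lambda$ on which (H) holds. Divide it into $O(\langle\nu/\Lambda\rangle)$ intervals of length at most $1/\max(\nu,\Lambda)$. Then (5.1), (5.4) and the Littlewood–Paley inequality give

$$
\|\nabla p\|_{L^4(I\times\mathbb T^2)}^2\lesssim\sum_\nu\|U_\nu\|_{L^4(I\times\mathbb T^2)}^2\lessapprox1,\tag{5.5}
$$

where square summability is used for $\nu\le\Lambda$.

Normalize $[u_j]=1$. Write $u=u_3$, let $S=S_\pm$ according to its sign, and put $d_\nu=[U_\nu]$. For $\nu\le\lambda$ set $y^\nu=\chi b(p_{\le\nu})u$. We claim that

$$
\|y^\lambda\|_X\lessapprox\ell^{1/2}.\tag{5.6}
$$

Since $\|p_{\le\nu}\|_\infty\lesssim L$, the mean value theorem and (5.2) give

$$
\|y^\lambda-y^\nu\|_{L^2}\lessapprox\sum_{\nu<\nu'\le\lambda}\|p_{\nu'}u\|_{L^2(J\times\mathbb T^2)}\lesssim\sum_{\nu<\nu'\le\lambda}(\nu'\lambda)^{-1/2}d_{\nu'}.\tag{5.7}
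$$

Next, $\|\nabla p_{\le\nu}\|_\infty\lesssim\nu\le\lambda$ by the energy bound. The chain rule therefore gives
$$
|Sy^\nu|\lessapprox\omega|u|+|Su|+\big(|\nabla\theta_{\le\nu}|+|\nabla^2p_{\le\nu}|+\lambda|\nabla p_{\le\nu}|\big)|u|+|\nabla p_{\le\nu}||\nabla u|
$$
on $J$. By (5.2),

$$
\|Sy^\nu\|_{L^2}\lessapprox\omega^{1/2}+\sum_{\nu'\le\nu}(\nu'\lambda)^{1/2}d_{\nu'}.\tag{5.8}
$$

For $M>\omega$, choose $\nu=\min(\lambda,M/\lambda)$. We have $\|Q_My^\lambda\|_{L^2}\lesssim\|y^\lambda-y^\nu\|_{L^2}+M^{-1}\|Sy^\nu\|_{L^2}$, so (5.7) and (5.8) yield
$$
M^{1/2}\|Q_My^\lambda\|_{L^2}\lessapprox\Big(\frac\omega M\Big)^{1/2}+\sum_{\nu'\le\lambda}d_{\nu'}\min\Big(\frac{\nu'\lambda}M,\frac M{\nu'\lambda}\Big)^{1/2}.
$$
Also $\omega^{1/2}\|y^\lambda\|_{L^2}\lessapprox1$. Summing over $M$ and using (5.4) proves (5.6).

Let $P^\sharp$ be the spatial projection onto $\lambda/8\le|\xi|\le8\lambda$. The function $P^\sharp y^\lambda$ is supported in $J$. So (a), Lemma 5.1 and (5.6) give the required bound for $\iint u_1u_2P^\sharp y^\lambda$.

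The remainder $\chi b(p)u-P^\sharp y^\lambda$ equals
$$
P^\sharp\big(\chi\,(b(p)-b(p_{\le\lambda}))\,u\big)+(1-P^\sharp)\big(\chi\,(b(p)-(b(p))_{\le\lambda/8})\,u\big).
$$
By (5.5), both differences involving $b$ have $L^4(J\times\mathbb T^2)$ norm $\lessapprox\lambda^{-1}$. Putting each $u_j$ in $L^4$, we see that the remainder contributes $\lessapprox\lambda^{-1}\le(\mu\lambda)^{-1/2}$. $\square$

## 6. The energy increment on one window

**Proposition 6.1.** *Suppose (H) holds on an interval $I$ with $|I|\le1/\Lambda$. Let $\chi$ be Lipschitz on $\mathbb R$ and supported in $I$, with $|\chi|\le1$ and $|\chi'|\le4\Lambda$. There is an absolute exponent $C_0$ such that*
$$
\int_I|\dot E|\lesssim L^{C_0}\Lambda^{11/3},\qquad\Big|\int\chi\dot E\Big|\lesssim L^{C_0}\ell^{1/2}\Lambda^3.\tag{6.1}
$$

*Proof.* With $\rho=\lambda/\Lambda$, define
$$
\beta=\|\nabla p\|_4+\sum_\lambda(\rho^{1/2}+\rho^{3/2})\|U_\lambda\|_4,\qquad\gamma=\sum_\lambda(\rho^{1/2}+\rho)\|U_\lambda\|_\infty .
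$$
Bernstein's inequality gives $\gamma\lesssim\Lambda^{1/2}\beta$. Dividing $I$ into $O(\langle\rho\rangle)$ subintervals and using (5.1) and (5.4), we get on $I$
$$
\|U_\lambda\|_{L^4L^4}\lessapprox\langle\rho\rangle^{-7/4},\quad\|U_\lambda\|_{L^3L^\infty}\lessapprox\lambda^{1/3}\langle\rho\rangle^{-5/3},\quad\|U_\lambda\|_{L^2L^\infty}\lessapprox(\log2\lambda)^{1/2}\langle\rho\rangle^{-3/2}.
$$
Summing these and using (5.5),

$$
\|\beta\|_{L^4(I)}\lessapprox1,\qquad\|\gamma\|_{L^2(I)}\lessapprox\ell^{1/2},\qquad\|\gamma\|_{L^3(I)}+\|\theta\|_{L^3(I;L^\infty)}\lessapprox\Lambda^{1/3}.\tag{6.2}
$$

Put $h=-\Delta^2\eta=a-F$. Write $Wh=H^0+R$, where $H^0=\sum_\lambda W^0_\lambda h_\lambda$. Lemma 2.3 and (4.2) give

$$
\|H^0\|_{L^2_zL^4_x}\lessapprox\Lambda^{3/2}\beta,\qquad\|R\|_{\mathbb H}\lessapprox\Lambda^{1/2}\|\nabla p\|_4\,\beta\lesssim\min(\Lambda^{1/2}\beta^2,\Lambda\beta).\tag{6.3}
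$$

From the definition of $\tilde\theta$,

$$
\sup_{z\le0}\|D\tilde\theta\|_4\lesssim\Lambda\beta,\qquad\|D\tilde\theta\|_{L^\infty}\lesssim\Lambda\gamma\lesssim\Lambda^{3/2}\beta.\tag{6.4}
$$

*Step 1: the terms $k_2$ and $k_3$ in (4.5).* By (4.4) and Lemma 4.1, $Z(\theta)\lessapprox\Lambda^{1/2}\gamma$ and $Z(F)\lessapprox\Lambda^{5/2}$. By (6.3) and (6.4), $Z(h)\lessapprox\Lambda^{5/2}\beta^2$. Thus (2.8) gives
$$
|k_2(\theta,a)|+|k_3(\theta,\theta)|\lessapprox\Lambda^3\gamma(1+\beta^2)+\Lambda^2\gamma^3 .
$$
By (6.2), the integral of this over $I$ is $\lessapprox\ell^{1/2}\Lambda^3$.

Moreover, (2.7) and (6.2) give
$$
\int_I|k_1(a,a)|\lessapprox\Lambda^4|I|^{2/3}\Lambda^{1/3}\le\Lambda^{11/3}.
$$
This proves the first estimate in (6.1).

*Step 2: reduction of $k_1(a,a)$.* By (2.7), (4.2) and Lemma 4.1, $|k_1(a,a)-k_1(h,h)|\lessapprox\Lambda^4$. Define
$$
\mathcal T=-\int_{\mathbb H}A'(p)[\nabla\theta]\,H^0\cdot H^0 .
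$$
By (2.6), (6.3) and (6.4),
$$
|k_1(h,h)-\mathcal T|\lessapprox\|\nabla\theta\|_4\|H^0\|_{L^2_zL^4_x}\|R\|_{\mathbb H}+\|\nabla\theta\|_\infty\|R\|_{\mathbb H}^2\lessapprox\Lambda^3\beta^4 .
$$
For $\|R\|_{\mathbb H}^2$ we used each of the two bounds in (6.3) once. Both errors have integral $\lessapprox\Lambda^3$ over $I$.

*Step 3: the main term.* Insert the series of Lemma 2.3 into $\mathcal T$ and integrate in $z$. By (2.9), $\mathcal T$ is the sum over $\lambda_1,\lambda_2,\lambda_3$, over $m,m'\in\mathbb Z^2$ and over $i=1,2$ of terms
$$
\frac{\langle m\rangle^{-3}\langle m'\rangle^{-3}}{\max(\lambda_1,\lambda_2)}\int_{\mathbb T^2}b(p)\,h_{\lambda_1}(x+m/\lambda_1)\,h_{\lambda_2}(x+m'/\lambda_2)\,\partial_i\theta_{\lambda_3}\,dx .
$$
The function $b$ depends on the indices, but satisfies the hypothesis of Lemma 5.2 uniformly. The sums over $m$ and $m'$ converge.

Let $\rho_1\le\rho_2\le\rho_3$ be the three ratios $\lambda_j/\Lambda$ arranged in increasing order. Writing the three factors in terms of waves produces the weight
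$$
\frac{\lambda_1^2\lambda_2^2\lambda_3}{\max(\lambda_1,\lambda_2)}\le\Lambda^4\rho_1\rho_2^2\rho_3 .
$$
A partition of unity splits $\chi$ into $O(\langle\rho_3\rangle)$ cutoffs admissible in Lemma 5.2. That lemma and (5.4) give
$$
\Big|\int\chi\mathcal T\Big|\lessapprox\ell^{1/2}\Lambda^3\sum_{\rho_1\le\rho_2\le\rho_3}\frac{\rho_1^{1/2}}{\langle\rho_1\rangle^2}\,\frac{\rho_2^2}{\langle\rho_2\rangle^2}\,\frac{\rho_3^{1/2}}{\langle\rho_3\rangle}.
$$
The sum over $\rho_1$ is $O(1)$, and the sum over $\rho_2\le\rho_3$ is $O(\log(2+\rho_3))$. The remaining dyadic sum converges. $\square$

## 7. The global bound

Inserting $L\lesssim\ell^{1/2}$ into (6.1) would not exclude blow-up. We use dispersion again to show that the slope is much smaller on most windows.

**Proposition 7.1.** *Suppose $Y(t_0)=\Lambda^2$, $Y(t_1)=4\Lambda^2$, and $Y\le4\Lambda^2$ on $[t_0,t_1]$. If $\Lambda$ exceeds a constant depending only on $g$ and the energy, then*
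$$
T:=t_1-t_0\gtrsim\ell^{-1/2}(\log\ell)^{-C_0}.
$$

*Proof.* By (4.3), (H) holds throughout with $L\lesssim\ell^{1/2}$. For large $\Lambda$, Lemma 4.2 gives $E(t_1)-E(t_0)\ge14\Lambda^4$. The first estimate in (6.1) then forces $T>1/\Lambda$. We may also assume $T\le1$.

Divide $[t_0,t_1]$ into equal intervals of length between $1/(4\Lambda)$ and $1/(2\Lambda)$. Take the associated piecewise linear partition of unity. It consists of two end functions and $O(\Lambda T)$ tent functions. We call the supports of the tent functions *windows*.

*Step 1: an averaged bound on the slope.* Let $\tilde U=U+\Pi\psi$, so that $\operatorname{Im}\tilde U=\Delta\eta$. By (3.1),
$$
S_+\tilde U=-g\eta-\Pi N-i\Delta\Pi\psi .
$$
By (2.4), (2.5) and Bernstein's inequality, $\|\tilde U_\nu\|_2\lesssim\ell^{1/2}$ and $\|S_+\tilde U_\nu\|_2\lesssim\nu\ell^{1/2}$.

Apply (5.1) with $\omega=\nu$ on at most $\nu$ intervals covering $[t_0,t_1]$. Since $\|p_\nu\|_\infty\lesssim\nu^{-1/2}\|\tilde U_\nu\|_4$, we obtain

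$$
\int_{t_0}^{t_1}\|p_\nu\|_\infty^4\,dt\lesssim\ell^2/\nu.\tag{7.1}
$$

*Step 2: counting bad windows.* Put $C_1=C_0+8$. Call a window *bad* if $\|p_\nu(t)\|_\infty\ge1/\ell$ for some $t$ in it and some $\nu$ with $\ell^{C_1}\le\nu\le\Lambda\ell^{-C_1}$.

The energy bound gives $\|\partial_tp_\nu\|_\infty\lesssim\nu^2$. So a window that is bad because of $\nu$ contributes $\gtrsim\ell^{-4}\min(\ell^{-1}\nu^{-2},\Lambda^{-1})$ to (7.1). The windows have bounded overlap. The number of bad windows is therefore at most
$$
C\ell^7\sum_{\ell^{C_1}\le\nu\le\Lambda\ell^{-C_1}}(\nu+\Lambda/\nu)\lesssim\Lambda\ell^{7-C_1}.
$$

On every other window, $\|p\|_\infty\lesssim\log\ell$. Indeed, the $O(\ell)$ frequencies in the stated range contribute $O(1)$ in total. By (4.3), so do the frequencies above $\Lambda$. There remain $O(\log\ell)$ frequencies, each contributing $O(1)$.

*Step 3: summation.* Apply the second estimate in (6.1) on each window, with that window's value of $L$. Apply the first estimate to the two end functions. This gives
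$$
14\Lambda^4\lesssim T\Lambda^4\ell^{1/2}(\log\ell)^{C_0}+\Lambda^4\ell^{\,7-C_1+(C_0+1)/2}+\ell^{C_0/2}\Lambda^{11/3}.
$$
The last two terms are $o(\Lambda^4)$, and the proposition follows. $\square$

For $4^j>Y(0)$, let $t_j$ be the first positive time at which $Y=4^j$. For large $j$, if $t_{j+1}$ exists, the proposition gives
$$
t_{j+1}-t_j\gtrsim j^{-1/2}(\log j)^{-C_0}.
$$
Summing, $t_j\gtrsim j^{1/2}(\log j)^{-C_0}$ whenever $j\ge C\log(2+Y(0))$. The equation is reversible in time. Hence **(1.5) holds for the solutions of (3.1), uniformly in $n$.**

## 8. Proof of Theorem 2

Fix a bounded time interval. Constants may now depend on this interval, on $s$, and on the uniform $H^4\times H^2$ bound just proved.

### 8.1. Higher norms

We continue to work with (3.1). Let $\Theta=(1-\Delta)^{1/2}$ and $\|w\|_{(\sigma)}=\|w\|_{L^2_zH^\sigma_x}$.

The matrix $A$ is bounded in $H^3\subset W^{1,\infty}$. Differentiating the variational equations once in $x$ and interpolating gives

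$$
\|Wf\|_{(\sigma)}\lesssim\|f\|_{H^{\sigma-1/2}},\qquad\|\mathcal P\mathcal G\|_{(\sigma)}\lesssim\|\mathcal G\|_{(\sigma)}\qquad(0\le\sigma\le1).\tag{8.1}
$$

For $\sigma\ge1$ and $r\in\{0,\frac12\}$ we have

$$
\|[\Theta^\sigma,A]w\|_{H^{-r}}\lesssim\|A\|_{H^3}\|w\|_{H^{\sigma-1-r}}+\|A\|_{H^{\sigma+1/2}}\|w\|_{H^{1/2}}.\tag{8.2}
$$

Indeed, the commutator has Fourier kernel $(\langle\xi\rangle^\sigma-\langle\xi'\rangle^\sigma)\hat A(\xi-\xi')$. If $|\xi-\xi'|\le|\xi'|/2$, the first factor is $O(|\xi-\xi'|\langle\xi'\rangle^{\sigma-1})$, and Young's inequality applies. Otherwise it is $O(\langle\xi-\xi'\rangle^\sigma)$, and we use $H^{1/2}\cdot H^{1/2}\subset L^2$.

By (2.1), $\Theta^\sigma Wf-W\Theta^\sigma f=-\mathcal P[\Theta^\sigma,A]Wf$. Induction on the integer part of $\sigma$ and the trace theorem now give

$$
\|Kf\|_{H^{\sigma+1/2}}+\|Wf\|_{(\sigma)}\lesssim\|f\|_{H^{\sigma-1/2}}+\|\eta\|_{H^{\sigma+3/2}}\|f\|_2\qquad(\sigma\ge0).\tag{8.3}
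$$

Let $Y_s=1+\|\eta\|_{H^{s+2}}+\|\theta\|_{H^s}$. By (8.3), (2.2) and the usual tame product and composition estimates,
$$
\|\psi\|_{H^{s+1}}+\|\underline v\|_{H^s}+\|\mathcal N\|_{H^s}\lesssim Y_s .
$$
Here one treats $s=2$ first, which bounds $\nabla\psi$ and $\underline v$ in $L^\infty$.

Equation (4.1) gives $\|a\|_2\lesssim1$. With (8.3) it also gives $\|a\|_{H^{s-2}}\lesssim Y_s+\|a\|_{H^{s-5/2}}$. By interpolation, $\|a\|_{H^{s-2}}\lesssim Y_s$.

For mean-zero $f$,
$$
\langle[\Theta^s,K]a,f\rangle=-\int_{\mathbb H}[\Theta^s,A]Wa\cdot Wf .
$$
So (8.1)–(8.3), with $r=\frac12$, imply $\|[\Theta^s,K]a\|_2\lesssim Y_s$.

Apply $\Theta^s$ to (4.1), pair with $\Theta^s\theta$, and use (2.7). The quantity
$$
E_s=1+\|\Theta^s\theta\|_2^2+k(\Theta^s\theta,\Theta^s\theta)+\langle\mathcal L\Theta^s\eta,\Theta^s\eta\rangle\sim Y_s^2
$$
satisfies $|\dot E_s|\lesssim E_s$. Hence

$$
E_s(t)\le e^{C|t|}E_s(0).\tag{8.4}
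$$

The weak solution of Section 3 therefore lies in $L^\infty_{\rm loc}(H^{s+2}\times H^s)$ and satisfies (1.5). It conserves energy, because the approximations now converge strongly in $H^2\times L^2$. It also satisfies, locally in time,

$$
a\in L^\infty_tL^2_x,\qquad\nabla\theta\in L^4_tL^\infty_x,\qquad v\in L^\infty_tL^2_zH^2_x,\qquad\partial_tv\in L^\infty_tL^2_zL^4_x,\tag{8.5}
$$

because these bounds hold uniformly for the approximations. The second comes from (6.2) and (6.4) with a fixed $\Lambda$, and the third from (8.3). The last follows from (8.1), $H^{1/2}\subset L^4$, and the identity $\partial_t(W\theta)=Wa-\mathcal P\big((\partial_tA)W\theta\big)$.

### 8.2. Weak–strong uniqueness

Let $\eta$ be this solution, and let $\eta_1$ be any weak solution. Pull back each velocity to $\mathbb H$ using its own surface. Put $\zeta=\eta_1-\eta$, $q=\nabla\zeta$, and
$$
w=D\Phi=(V+pB,B),\qquad\Sigma=Aw=(V,B-p\cdot V).
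$$
Define $w_1$ and $\Sigma_1$ in the same way.

Since $p_1\in L^\infty_tL^4_x$, the fields $w_1,\Sigma_1$ lie in $L^2_zL_x^{4/3}$. By (8.5), the fields $w,\Sigma,\dot w,\dot\Sigma$ lie in $L^2_zL^4_x$. Consequently

$$
\langle\psi_1,\theta\rangle=\int_{\mathbb H}w_1\cdot\Sigma,\qquad\langle\psi_1,a\rangle=\int_{\mathbb H}w_1\cdot\dot\Sigma,\qquad\langle\theta_1,\dot\psi\rangle=\int_{\mathbb H}\Sigma_1\cdot\dot w.\tag{8.6}
$$

For the first two identities, test (2.1) and its time derivative with horizontal mollifications of $\Phi_1$. For the third, test (1.3) for $\phi_1$ with $\dot\Phi(x,y-\eta_1(x))$, which belongs to $\dot H^1(\Omega_{\eta_1})$.

Define the relative energy
$$
\mathcal R=\mathcal E_1+\mathcal E-\langle\theta_1+\psi_1,\theta\rangle-\langle\mathcal L\eta_1,\eta\rangle+\int_{\mathbb H}BV\cdot q .
$$
By (8.6),
$$
\mathcal R=\tfrac12\|\zeta_t\|_2^2+\tfrac12\langle\mathcal L\zeta,\zeta\rangle+\tfrac12\|v_1-v\|_{\mathbb H}^2-\int_{\mathbb H}(B_1-B)V\cdot q .
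$$
We have $V\in L^2_zL^\infty_x$ and $\|q\|_2^2\le\|\zeta\|_2\|\Delta\zeta\|_2$. So for a large constant $C$,
$$
\mathcal R+C\|\zeta\|_2^2\sim\mathcal D:=\|\zeta_t\|_2^2+\|\Delta\zeta\|_2^2+\|v_1-v\|_{\mathbb H}^2 .
$$

Test the equation for $\eta_1$ with $\theta$; this is justified by mollification and (8.5). Use also $\dot\psi=-a-N-\mathcal L\eta$. We find that $\mathcal R-\mathcal E_1-\mathcal E$ is absolutely continuous, with derivative

$$
\langle\theta_1,\dot\psi\rangle-\langle\psi_1,a\rangle-\int_{\mathbb H}(B_1V_1+BV)\cdot\nabla\theta+\int_{\mathbb H}\partial_t(BV)\cdot q.\tag{8.7}
$$

Direct expansion gives
$$
\Sigma_1\cdot\dot w-w_1\cdot\dot\Sigma=(BV_1+B_1V)\cdot\nabla\theta-(\dot BV_1+B_1\dot V)\cdot q .
$$
By (8.6), the expression (8.7) therefore equals
$$
-\int_{\mathbb H}(B_1-B)(V_1-V)\cdot\nabla\theta-\int_{\mathbb H}\big(\dot B(V_1-V)+(B_1-B)\dot V\big)\cdot q .
$$
By (8.5) and $\|q\|_4\lesssim\|\Delta\zeta\|_2$, its absolute value is $\lesssim(1+\|\nabla\theta\|_\infty)\mathcal D$.

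Since $\mathcal E_1(t)\le\mathcal E_1(0)$, Gronwall's lemma gives $\mathcal D(t)\lesssim\mathcal D(0)$ on bounded time intervals. This proves part 2.

### 8.3. Conclusion

*Continuity in time.* By Lemma 2.2, the term $k(\Theta^s\theta,\Theta^s\theta)$ is continuous under weak convergence in $H^{s+2}\times H^s$. So (8.4) passes to the limit. It shows that the norm defined by the remaining quadratic terms of $E_s$ is upper semicontinuous at $t=0$. Together with weak continuity, this gives strong continuity at $t=0$. By part 2 we may restart the construction at any time, so $(\eta,\theta)\in C(\mathbb R;H^{s+2}\times H^s)$.

*Uniqueness in this class.* By part 2, it suffices to show that any solution of (1.4) in this class conserves energy. Estimates (2.5)–(2.7) and (8.3) extend to it by approximation. They show that $\theta+\psi$ is locally Lipschitz in time with values in $L^2$, and that $K(\eta(t))$ is locally Lipschitz in the operator norm on $L^2$. Thus $\theta=(I+K)^{-1}(\theta+\psi)$ is locally Lipschitz in $L^2$. Pairing (1.4) with $\theta$ and using (2.6) gives $\dot{\mathcal E}=0$.

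*Smooth data.* In this case the solution is continuous in time with values in every Sobolev space. Repeated time differentiation of (4.1), with $\Pi$ now the projection onto mean-zero functions, gives smoothness in time. By elliptic regularity, $\phi$ is smooth up to the boundary. Defining $P$ by Bernoulli's equation gives a global smooth solution of (1.1). $\square$
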